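\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\setlist[enumerate,1]{label={(\alph*)}}
\setlist[enumerate,2]{label={(\roman*)}}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}

\title[Quadratic curvature decay on Stein manifolds]{K\"ahler metrics of quadratic curvature decay on Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By a theorem of Gromov, every open manifold carries a complete Riemannian metric whose curvature decays like the inverse square of the distance from a point. We prove the K\"ahler analog for all Stein manifolds, including those of infinite topological type. The metric has linearly growing injectivity radius and almost Euclidean volume growth, and its asymptotic curvature bounds depend only on the dimension. The method also gives every co-oriented contact manifold a contact form of bounded geometry.
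\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a connected non-compact manifold with base point $o$. Given a Riemannian metric on $X$, write $\Rm$ for its curvature, $\inj(p)$ for its injectivity radius at $p$, and $r(p)$ for the distance from $o$ to $p$. Greene~\cite{Gre} showed that $X$ carries a complete metric of bounded geometry, and M\"uller and Nardmann~\cite{MN} found one in every conformal class. Gromov~\cite{Gro} observed that $X$ carries a complete metric of \emph{quadratic curvature decay}, that is,
\begin{equation}\label{eq:decay}
|\Rm|\leq \frac{C}{(1+r)^2}.
\end{equation}
A proof appears in the work of Lott and Shen~\cite{LS}. So~\eqref{eq:decay} places no restriction on a smooth manifold.

This paper asks whether~\eqref{eq:decay} restricts a complex manifold when the metric is required to be K\"ahler. The classical constructions use a model at infinity. Strictly pseudoconvex domains carry complete K\"ahler metrics of bounded geometry~\cite{CY80}, but these are asymptotic to the complex hyperbolic metric and their curvature does not decay. Complements of smooth ample divisors carry asymptotically conical K\"ahler metrics, which satisfy~\eqref{eq:decay}; see for example~\cite{TY}. In the converse direction, a complete Ricci-flat K\"ahler manifold with maximal volume growth which satisfies~\eqref{eq:decay} is a resolution of an affine variety~\cite{Liu}. We show that, by itself, inequality~\eqref{eq:decay} places no restriction on a Stein manifold.

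\begin{tm}\label{tm:main}
Let $X$ be a connected Stein manifold of complex dimension $n\geq1$, and let $\omega_0$ be a K\"ahler form on $X$. There is a smooth plurisubharmonic exhaustion $\varphi$ such that $\omega=\omega_0+\ddb\varphi$ is complete and has the following properties.
\begin{enumerate}
\item\label{it:curv} For every $k\geq0$,
\[
\limsup_{p\to\infty}\,r(p)^{2+k}\,|\nabla^k\Rm|(p)\leq C(n,k).
\]
\item\label{it:inj} $\liminf_{p\to\infty}\inj(p)/r(p)\geq c(n)>0$.
\item\label{it:vol} $\Vol\{r\leq R\}=R^{2n+o(1)}$ as $R\to\infty$.
\end{enumerate}
\end{tm}

The exponent in~\ref{it:curv} cannot be raised, the error term in~\ref{it:vol} cannot be dropped, and holomorphic convexity cannot take the place of the Stein condition.

\begin{pr}\label{pr:sharp}\mbox{}
\begin{enumerate}
\item\label{it:s1} For $\epsilon>0$, the Stein manifold $(\C\setminus\Z)\times\C^{n-1}$ has no complete metric with $|\Rm|=O(r^{-2-\epsilon})$.
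\item\label{it:s2} The unit ball of $\C^n$ has no complete K\"ahler metric satisfying~\eqref{eq:decay} with $\liminf \inj/r>0$ and $\Vol\{r\leq R\}=O(R^{2n})$.
\item\label{it:s3} There is a holomorphically convex K\"ahler surface on which every K\"ahler metric has unbounded curvature.
\end{enumerate}
\end{pr}

The Riemannian theorems can be proved by conformal changes, which destroy the K\"ahler condition when $n\geq2$. Instead we take $\varphi=e^{\sigma(\rho)}$, where $\rho$ is a strictly plurisubharmonic exhaustion and $\sigma'$ is very large but varies slowly as a function of $\sigma$. An anisotropic rescaling, of the kind used in~\cite{CY80,Pi}, shows that $\omega$ has bounded geometry at the length scale $\sqrt{\varphi}$.

Most of the work goes into comparing $\sqrt\varphi$ with $r$. The comparison needs a descending path from every point to a fixed compact set, and local minima of $\rho$ obstruct such paths. Theorem~\ref{tm:onemin} provides an exhaustion with only one local minimum. Cancellation of critical points of plurisubharmonic functions is due to Cieliebak and Eliashberg~\cite[Ch.~10]{CE}, building on~\cite{El}. Their theorem is formulated for a cobordism containing two critical points. In Section~\ref{sec:onemin} we follow their idea of lowering the function near a stable disk. We give a direct proof of the local statement for indices $0$ and $1$, in a form that can be applied infinitely many times.

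The same choice of $\sigma$ yields a contact version of the theorem of M\"uller and Nardmann. Let $(M,\xi)$ be a co-oriented contact manifold, and let $J$ be a compatible complex structure on $\xi$. A positive contact form $\alpha$ determines a metric $g_\alpha$, which equals $d\alpha(\cdot,J\cdot)$ on $\xi$ and for which the Reeb field is a unit normal to $\xi$. Extend $J$ by zero on the Reeb field.

\begin{tm}\label{tm:contact}
For every connected $(M,\xi,J)$ there is a contact form $\alpha$ for $\xi$ such that $g_\alpha$ is complete, its injectivity radius is bounded away from zero, and $\Rm$, $\alpha$, $J$ and each of their covariant derivatives are bounded. In particular, the Reeb flow of $\alpha$ is complete.
\end{tm}

We do not determine which non-Stein K\"ahler manifolds carry complete K\"ahler metrics satisfying~\eqref{eq:decay}. Proposition~\ref{pr:sharp}\ref{it:s3} shows that compact curves give obstructions.

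\section{Rescaled charts}
\subsection{Preliminaries on slowly varying functions}
The following lemma replaces an arbitrary growth condition by one that is regular at its own scale. It plays the role of the flatzoomer lemma of~\cite{MN}.

\begin{lm}\label{lm:slow}
Let $K:[0,\infty)\to[1,\infty)$ be nondecreasing. There is an increasing convex diffeomorphism $\sigma:\R\to\R$ with $\sigma(0)=0$ and the following properties. Write $a=\sigma'$.
\begin{enumerate}
\item\label{it:big} $a(t)\geq K(t)$ for $t\geq0$, and $0\leq a'\leq a^2$.
\item\label{it:subexp} $\log a(t)=o(\sigma(t))$ as $t\to\infty$.
\item\label{it:resc} On $[-1,1]$, the functions
\[
\sigma_t(y):=\sigma\big(t+y/a(t)\big)-\sigma(t)
\]
satisfy $\frac12\leq\sigma_t'\leq2$ and $|\sigma_t^{(k)}|\leq C_k$, with $C_k$ universal.
\end{enumerate}
\end{lm}
\begin{proof}
We construct the inverse of $\sigma$ in the form $T(s)=\int_0^se^{-\ell}$. Choose integers $N_0<N_1<\cdots$ with
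\[
e^{N_j}>\max\{K(j+1),\,40(j+1)\}.
\]
Fix a smooth nondecreasing function from $[0,1]$ onto $[0,1]$, constant near the endpoints, with derivative at most $2$. Put $\ell=N_0$ on $(-\infty,0]$.

Suppose $\ell$ is defined up to a point where $T=j$ and $\ell=N_j$. Raise $\ell$ to $N_{j+1}$ in unit steps, each a copy of the fixed function stretched to length $20(j+1)$. Over these steps, $T$ increases by at most
\[
20(j+1)\sum_{i\geq N_j}e^{-i}<1.
\]
Then keep $\ell$ constant until $T=j+1$. This defines $\ell$ on $\R$. We have $0\leq\ell'\leq\frac1{10}$, the higher derivatives of $\ell$ are universally bounded, and $\ell'(s)\to0$ as $s\to\infty$. Since $a=e^{\ell\circ\sigma}$, parts~\ref{it:big} and~\ref{it:subexp} follow.

The function $\sigma_t$ is inverse to $x\mapsto\int_0^xe^{\ell(s)-\ell(s+v)}dv$, where $s=\sigma(t)$. For $|v|\leq2$, the integrand lies in $[e^{-1/5},e^{1/5}]$ and has universally bounded derivatives. This gives~\ref{it:resc}.
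\end{proof}

\subsection{Conventions}
An exhaustion is a smooth real function with compact sublevel sets. For a real function $f$ on a complex manifold and a tangent vector $v$, write
\[
\partial f(v)=\sum_j f_{z_j}v_j,\qquad L(f)(v)=\sum_{j,k}f_{z_j\bar z_k}v_j\bar v_k.
\]
Thus
\begin{equation}\label{eq:chain}
L(\chi\circ f)=\chi'(f)L(f)+\chi''(f)|\partial f|^2.
\end{equation}
For a complex quadratic form $Q$ on $\C^n$, put $\|Q\|=\sup_{|w|=1}|Q(w)|$. The Euclidean ball of radius $c$ about the origin is $B_c$. In this section, $c$ and $C$ are positive constants depending only on $n$, and $C_k$ depends only on $n$ and $k$.

\begin{df}\label{df:std}
A critical point $p$ of $\rho$ is \textbf{standard} if there are holomorphic coordinates centered at $p$ in which
\begin{equation}\label{eq:std}
\rho=\rho(p)+|z|^2+2\sum_{j=1}^{\nu}\re z_j^2
\end{equation}
for some $0\leq\nu\leq n$. Such a point is nondegenerate of index $\nu$.
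\end{df}

\subsection{The K\"ahler metric}
We deduce Theorem~\ref{tm:main} from the next result, which is established in Section~\ref{sec:onemin}.

\begin{tm}\label{tm:onemin}
Every connected Stein manifold of positive dimension has a strictly plurisubharmonic exhaustion with only standard critical points, exactly one of which is a local minimum.
\end{tm}

Fix such an exhaustion $\rho\geq0$. For each $p\in X$, choose a holomorphic chart $w$ centered at $p$, with image $B_{r_p}$, in which
\begin{equation}\label{eq:taylor}
\rho=\rho(p)+2b\re w_n+|w|^2+\re Q(w)+E(w).
\end{equation}
Here $b\geq0$, $Q$ is a complex quadratic form, and $E=O(|w|^3)$. All three depend on $p$. We obtain these charts from a locally finite atlas by affine changes of coordinates. So we may assume that $1/r_p$ and each $C^k$ norm of $\rho$ and $\omega_0$ in the chart are bounded as $p$ ranges over a compact set.

Let $U$ be a union of small disjoint open neighborhoods of the critical points. For $p\in U$, we obtain the chart from~\eqref{eq:std} by a translation and a unitary map. Then $E=0$ and $\|Q\|\leq2$, with equality unless $p$ is in the neighborhood of the minimum. On compact subsets of $X\setminus U$, the number $b$ is bounded away from zero. Put
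\[
\omega_1=\omega_0+\ddb\rho+i\partial\rho\wedge\bar\partial\rho.
\]

Choose a nondecreasing function $K\geq1$ so large that the following conditions hold whenever $t=\rho(p)$ and $A\geq K(t)$.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} $r_p\sqrt A\geq2$.
\item\label{K2} For $k\leq t+3$, the function $AE(w/\sqrt A)$ and the pullback of $\omega_0$ by $w\mapsto w/\sqrt A$ have $C^k$ norm at most $1$ on $B_1$.
\item\label{K3} If $p\notin U$, then $b\sqrt A\geq100(1+\|Q\|)$.
\item\label{K4} The $\omega_1$-volume of $\{\rho\leq t\}$ is at most $A$.
\end{enumerate}
Let $\sigma$ be given by Lemma~\ref{lm:slow}, and set
\[
\varphi=e^{\sigma(\rho)},\qquad\omega=\omega_0+\ddb\varphi.
\]

\begin{lm}\label{lm:charts}
For every $p\in X$ there is a holomorphic embedding $\Phi_p:B_c\to X$ with $\Phi_p(0)=p$ and the following properties.
\begin{enumerate}
\item\label{it:c1} The form $\varphi(p)^{-1}\Phi_p^*\omega$ lies between $C^{-1}$ and $C$ times the Euclidean K\"ahler form.
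\item\label{it:c2} For $k\leq\rho(p)+1$, this form and the function $\varphi(p)^{-1}\Phi_p^*\varphi$ have $C^k$ norm at most $C_k$.
\item\label{it:c3} There is $\vartheta=\vartheta(n)<1$ such that, for $p$ outside a compact set, the image of $\Phi_p$ contains a point $p'$ with $\varphi(p')\leq\vartheta\varphi(p)$.
\end{enumerate}
\end{lm}
\begin{proof}
Write $t=\rho(p)$, $a=a(t)$ and $\mu=b\sqrt a$. Dilate the chart at $p$ by the factor $\sqrt a$. In the new coordinates, $F:=a(\rho-t)$ is given on $B_1$ by
\[
F=2\mu\re w_n+|w|^2+\re Q(w)+\tilde E(w),
\]
where $\tilde E=O(|w|^3)$ is controlled by~\ref{K2}. Moreover,
\begin{equation}\label{eq:phiF}
\varphi/\varphi(p)=e^{\sigma_t(F)}.
\end{equation}

Suppose first that $\mu\geq100(1+\|Q\|)$. Write $w=(w',w_n)$. The differential of the map
\[
w\mapsto\big(w',\,w_n+Q(w)/(2\mu)\big)
\]
is within $\frac1{100}$ of the identity on $B_1$. So this map has a holomorphic inverse $H:B_{1/2}\to B_1$. Define
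\[
\Phi_p(\zeta)=H\big(\zeta',\zeta_n/(2\mu)\big).
\]
By the Cauchy estimates, $\Phi_p$ has $C^k$ norm at most $C_k$ on $B_{1/4}$. By construction,
\begin{equation}\label{eq:FA}
F\circ\Phi_p=\re\zeta_n+|\Phi_p|^2+\tilde E\circ\Phi_p.
\end{equation}
Suppose next that $\mu<100(1+\|Q\|)$. Then $p\in U$ by~\ref{K3}, so $\|Q\|\leq2$, $\mu<300$ and $\tilde E=0$. In this case let $\Phi_p(\zeta)=\zeta$.

In both cases, $f=F\circ\Phi_p$ has $C^k$ norm at most $C_k$ on $B_{1/4}$ for $k\leq t+3$. At the origin we have $f=0$, $L(f)\geq0$ and
\[
L(f)(v)+|\partial f(v)|^2\geq\tfrac14|v|^2.
\]
Restrict to a ball $B_c$ on which $|f|\leq1$. Equation~\eqref{eq:phiF}, Lemma~\ref{lm:slow}\ref{it:resc} and~\ref{K2} give part~\ref{it:c2}. Since $\sigma_t'(0)=1$ and $\sigma_t''\geq0$, equation~\eqref{eq:chain} shows that the Levi form of $e^{\sigma_t(f)}$ is at least $\frac14|v|^2$ at the origin. After shrinking $c$, part~\ref{it:c1} follows from the case $k=1$ of part~\ref{it:c2}.

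We turn to part~\ref{it:c3}. Let $c_1=c_1(n)<c$ be small. In the first case, \eqref{eq:FA} gives
\[
f(0,-c_1)\leq-c_1+Cc_1^2\leq-c_1^2.
\]
In the second case, we may assume that $p$ is not in the neighborhood of the minimum. Then there is a unit vector $e$ with $Q(e)=-2$. Replacing $e$ by $-e$ if necessary, we have $\re e_n\leq0$, and so $f(c_1e)\leq-c_1^2$. By~\eqref{eq:phiF}, we may take $\vartheta=e^{-c_1^2/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:main}]
Let $s=\sqrt\varphi$. By parts~\ref{it:c1} and~\ref{it:c2} of Lemma~\ref{lm:charts}, $|ds|_\omega\leq C$. As $s$ is an exhaustion, $\omega$ is complete, and $s\leq Cr+s(o)$.

The point $p'$ of Lemma~\ref{lm:charts}\ref{it:c3} is at distance at most $Cs(p)$ from $p$, and $s(p')\leq\sqrt\vartheta\,s(p)$. Since $s\geq1$, iteration reaches a fixed compact set in finitely many steps. Summing a geometric series gives $r\leq Cs+O(1)$. Therefore, outside a compact set,
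\begin{equation}\label{eq:rs}
C^{-1}s\leq r\leq Cs.
\end{equation}

For $\rho(p)\geq k+1$, Lemma~\ref{lm:charts} bounds $|\nabla^k\Rm|$ at $p$ for the metric $s(p)^{-2}\omega$. For $\rho(p)\geq3$, it bounds the $C^2$ norm of the exponential map of this metric, read in the chart $\Phi_p$, on a ball of radius depending only on $n$. By the inverse function theorem, the exponential map is an embedding on a smaller such ball. Scaling back,
\[
|\nabla^k\Rm|(p)\leq C_ks(p)^{-2-k},\qquad\inj(p)\geq cs(p).
\]
With~\eqref{eq:rs}, this proves~\ref{it:curv} and~\ref{it:inj}.

The image of a chart centered at distance comparable to $R$ from $o$ gives $\Vol\{r\leq R\}\geq cR^{2n}$ for large $R$. On the other hand, \eqref{eq:chain} and $a'\leq a^2$ give $\omega\leq2\varphi\,a(\rho)^2\omega_1$. By~\ref{K4} and Lemma~\ref{lm:slow}\ref{it:subexp},
\[
\Vol\{\rho\leq t\}\leq2^ne^{n\sigma(t)}a(t)^{2n+1}=e^{(n+o(1))\sigma(t)}.
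\]
In view of~\eqref{eq:rs}, this proves~\ref{it:vol}.
\end{proof}

\subsection{The contact form}
\begin{proof}[Proof of Theorem~\ref{tm:contact}]
We may assume $M$ is non-compact, of dimension $2n+1$. Fix a positive contact form $\alpha_1$ and an exhaustion $\rho\geq0$. On the Heisenberg group $\R^{2n+1}$, let
\[
\alpha_0=dz+\tfrac12\sum_j(x_jdy_j-y_jdx_j).
\]
Trivialize $\ker\alpha_0$ by projection to the $(x,y)$ coordinates, and let $J_0$ be the standard complex structure. Left translations and linear symplectic maps of $(x,y)$ preserve $\alpha_0$. So a locally finite Darboux atlas yields, for each $p$, a chart centered at $p$ with image $B_{r_p}$, in which $\alpha_1=\alpha_0$ and $J(0)=J_0$. Moreover, there is a nondecreasing function $K\geq1$ such that $K(\rho(p))$ bounds $1/r_p$ and the $C^k$ norms of $\rho$ and of the matrix $J$ in this chart for $k\leq\rho(p)+1$.

Let $\sigma$ be given by Lemma~\ref{lm:slow}, and put $\alpha=e^{\sigma(\rho)}\alpha_1$. Given $p$, write $t=\rho(p)$ and $\epsilon=e^{-\sigma(t)/2}$. In the chart at $p$, let
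\[
\delta(x,y,z)=(\epsilon x,\epsilon y,\epsilon^2z).
\]
Then
\[
\delta^*\alpha=e^{\sigma_t(F)}\alpha_0,\qquad F=a(t)(\rho\circ\delta-t),
\]
and the matrix of $\delta^*J$ is $J\circ\delta$. By Lemma~\ref{lm:slow}\ref{it:subexp}, $a(t)^2\epsilon\to0$ as $p\to\infty$. Since $K\leq a$, the domain of $\delta$ eventually contains any given ball, and on that ball $F\to0$ and $J\circ\delta\to J_0$ with all derivatives.

Hence $\delta^*\alpha$, $\delta^*J$ and $\delta^*g_\alpha$ converge smoothly on compact sets to the corresponding left invariant tensors of the Heisenberg group. The maps $\delta$ are embeddings. So, outside a compact set, closed unit balls are compact, the injectivity radius is bounded below, and each covariant derivative of $\Rm$, $\alpha$ and $J$ is bounded. This implies the assertions about $g_\alpha$. The Reeb field has unit length, so it is complete.
\end{proof}

\subsection{Sharpness}
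\begin{proof}[Proof of Proposition~\ref{pr:sharp}]
By a theorem of Abresch~\cite{Ab}, a complete manifold with sectional curvature at least $-A(1+r)^{-2-\epsilon}$ has finite Betti numbers. This proves~\ref{it:s1}.

Suppose the unit ball had a metric as in~\ref{it:s2}. Fix a small $\epsilon>0$. For large $R$, metric balls of radius $\epsilon R/2$ centered on $\{r=R\}$ have volume at least a fixed multiple of $R^{2n}$, by volume comparison. So $\{r=R\}$ is covered by $N$ metric balls of radius $\epsilon R$ centered on it, with $N$ independent of $R$. By~\eqref{eq:decay} and the gradient estimate of~\cite{CY75}, positive harmonic functions satisfy a Harnack inequality on these balls with a constant independent of $R$.

Take distinct unit vectors $e_0,\ldots,e_N\in\C^n$, and let $h_j=1-\re\langle z,e_j\rangle$. These functions are positive, have infimum zero, and are harmonic for every K\"ahler metric. By the minimum principle, the minimum of $h_j$ on $\{r=R\}$ tends to zero. For each $R$, two of these minima are attained in the same ball. By the Harnack inequality, $\inf(h_i+h_j)=0$ for some $i\neq j$. But $h_i+h_j\geq2-|e_i+e_j|>0$.

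For~\ref{it:s3}, blow up $k$ distinct points of the fiber $\{k\}\times\C P^1$ of $\C\times\C P^1$, for each $k\geq1$. The resulting surface maps properly to $\C$, so it is holomorphically convex. It is K\"ahler, since the usual construction of a K\"ahler form on a blowup is local and the centers form a discrete set. For any K\"ahler form, all fibers have the same area $A$. The fiber over $k$ contains $k$ exceptional spheres, so one of them has area less than $A/k$. The Gauss curvature of a complex curve is at most the ambient holomorphic sectional curvature. By the Gauss--Bonnet theorem, the latter exceeds $4\pi k/A$ somewhere.
\end{proof}

\section{Proof of Theorem~\ref{tm:onemin}}\label{sec:onemin}
\begin{df}
A function $\rho$ is \textbf{Levi convex} if $L(\rho)(v)>0$ for every $v\neq0$ with $\partial\rho(v)=0$.
\end{df}

By~\eqref{eq:chain}, this property is preserved by composition with a function of positive derivative. If $\rho$ is Levi convex, then on any compact set $L(\rho)+A|\partial\rho|^2$ is positive for large $A$. So a Levi convex exhaustion becomes strictly plurisubharmonic after composition with a sufficiently convex increasing function. It is therefore enough to preserve Levi convexity while we remove the local minima.

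The argument has three parts. Lemma~\ref{lm:std} makes the critical points standard. Lemma~\ref{lm:cancel} cancels a local minimum against a point of index one by lowering the function in a thin tube around a suitable arc. Lemma~\ref{lm:arc} supplies the arcs. We then check that the cancellations can be carried out in a locally finite way. Throughout, $J$ is the complex structure of $X$.

\subsection{Standard critical points}
\begin{lm}\label{lm:std}
A strictly plurisubharmonic Morse function can be modified in arbitrarily small neighborhoods of its critical points so that they all become standard. The modification preserves strict plurisubharmonicity, the critical points, their indices and their values.
\end{lm}
\begin{proof}
By the unitary diagonalization of complex quadratic forms, there are holomorphic coordinates at a critical point $p$ in which
\[
\rho=\rho(p)+|z|^2+\sum_j\lambda_j\re z_j^2+O(|z|^3),\qquad\lambda_j\geq0.
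\]
Nondegeneracy means that $\lambda_j\neq1$. Let $q$ be the quadratic polynomial obtained by dropping the error term and replacing $\lambda_j$ by $0$ if $\lambda_j<1$ and by $2$ if $\lambda_j>1$. Given $\eta>0$, let $\psi$ be a function with values in $[0,1]$, equal to $1$ near $0$ and supported in $B_\eta$, such that
\[
|z||d\psi|+|z|^2|D^2\psi|\leq\eta.
\]
A slowly varying function of $\log|z|$ will do.

The Levi form of $\rho+\psi(q-\rho)$ is within $O(\eta)$ of the Euclidean one on $B_\eta$. Its differential at $z$ is within $O(\eta|z|)$ of that of a convex combination of $q$ and the quadratic Taylor polynomial of $\rho$. These combinations are uniformly nondegenerate. So, for small $\eta$, the origin is the only critical point in $B_\eta$.
\end{proof}

\subsection{Cancellation along an arc}
\begin{df}
An arc $\gamma$ is \textbf{admissible} for $\rho$ if $n=1$ or $d\rho(J\gamma')=0$ along $\gamma$.
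\end{df}
Gradient lines of $\rho$ for a Hermitian metric are admissible.

\begin{lm}\label{lm:cancel}
Let $\rho$ be Levi convex, and let $\gamma:[x_0,x_3]\to X$ be an embedded admissible arc. Write $\rho_0=\rho\circ\gamma$. Suppose the following for some $x_0<x_1<x_2<x_3$.
\begin{enumerate}
\item The points $p=\gamma(x_1)$ and $q=\gamma(x_2)$ are standard critical points of indices $1$ and $0$. In the coordinates~\eqref{eq:std}, $\gamma$ runs along the $\operatorname{Im}z_1$ axis near $p$ and along a straight line near $q$.
\item The only critical points of $\rho_0$ are $x_1$ and $x_2$, and $\rho_0(x_0)<\rho(q)$.
\end{enumerate}
Then there are an arbitrarily thin tube $V$ around $\gamma$ and a Levi convex function $\tilde\rho$, equal to $\rho$ outside a compact subset of the interior of $V$, such that on $V$
\[
d\tilde\rho\neq0\qquad\text{and}\qquad\rho_0(x_0)\leq\tilde\rho\leq\rho.
\]
\end{lm}
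\begin{proof}
We may replace $\rho$ by $e^{N\rho}$ with $N$ large and undo this at the end. So assume that $\rho$ is strictly plurisubharmonic near $\gamma$.

\emph{Coordinates.} Let $n\geq2$. Choose a Hermitian metric along $\gamma$ which is Euclidean near $p$ and $q$, and for which $\gamma'$ is orthogonal to $\ker\partial\rho$ at regular points. By admissibility, $d\rho$ vanishes on the real orthogonal complement of $\gamma'$. Parametrize $\gamma$ by arc length and complete $\gamma'$ to a unitary frame. This gives smooth tubular coordinates
\[
(x+iy_1,z')\in\C\times\C^{n-1},\qquad y=(y_1,z'),
\]
whose differential is complex linear along $\gamma=\{y=0\}$. In these coordinates,
\[
\rho=\rho_0(x)+h_x(y)+O(|y|^3),
\]
where $h_x$ is a real quadratic form, positive definite for $x$ near $x_1$ and $x_2$. If $n=1$, we get the same expansion by taking the $y$ direction tangent to the level sets.

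The substitution $x\mapsto x+N\rho_0'(x)|y|^2$ does not change the differential along $\gamma$, and adds $N\rho_0'(x)^2|y|^2$ to $h_x$. So we may assume that every $h_x$ is positive definite. Then, on a thin tube $V$,
\begin{equation}\label{eq:radial}
y\cdot\partial_y\rho>0\qquad\text{for }y\neq0.
\end{equation}

\emph{The function $\tilde\rho$.} Since $\rho_0(x_0)<\rho_0(x_2)$, there is a smooth function $w\geq0$, vanishing near $x_0$ and $x_3$, such that
\[
\rho_0'-w'>0.
\]
Let $b$ be the fourth power of a smooth function with values in $[0,1]$. We take it equal to $1$ near $x_0$ and $x_3$, with support disjoint from $\supp w$ and contained in $\{\rho_0'>0\}$. Then $|b'|\leq Cb^{3/4}$. Here and in the rest of the proof, constants may depend on the choices made so far.

We shall choose small positive numbers
\[
\beta,\quad\epsilon,\quad\mu,\quad\eta
\]
in this order, with $\beta\leq\frac1{10}$ and $\eta\leq\epsilon$. The constants do not depend on them. Let $\theta$ be a smooth nonincreasing function equal to $1$ on $[0,\epsilon/2]$ and to $0$ on $[\epsilon,\infty)$. Define
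\begin{gather*}
m(s)=\theta(s)\Big(\mu s^{-\beta}+\frac\eta s\Big),\qquad k(x)=\eta^3e^{-w(x)/\eta}+\epsilon b(x),\\
\tau=\sqrt{|y|^2+k(x)^2},\qquad\tilde\rho=\rho-\int_\tau^\infty m(s)\,ds.
\end{gather*}
As $k>0$, the function $\tilde\rho$ is smooth. It is at most $\rho$, and it equals $\rho$ where $\tau\geq\epsilon$, in particular near $\partial V$. Note that $|k|+|k'|+|k''|\leq C\epsilon$.

\emph{Absence of critical points.} On $\supp b$ we have $k=\eta^3+\epsilon b$, so $|k'|\leq Ck^{3/4}$ and
\begin{equation}\label{eq:ends}
m(k)|k'|\leq C(\mu+\eta^{1/4}).
\end{equation}
Off $\supp b$ we have $k\leq\eta^3$ and $k'=-kw'/\eta$, so
\begin{equation}\label{eq:middle}
|k'|\leq C\eta^2,\qquad m(k)k'=-w'\Big(1+\frac{\mu k^{1-\beta}}\eta\Big)=-w'+O(\eta).
\end{equation}
Therefore, on the axis $y=0$,
\[
\partial_x\tilde\rho=\rho_0'+m(k)k'=\rho_0'-w'+O(\mu+\eta^{1/4})>0.
\]
Off the axis, \eqref{eq:radial} gives
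\[
y\cdot\partial_y\tilde\rho=y\cdot\partial_y\rho+m(\tau)|y|^2/\tau>0.
\]
So $\tilde\rho$ has no critical point in $V$, and $\tilde\rho\geq\rho_0(x_0)$ there. If $n=1$, Levi convexity is automatic at regular points and the proof is complete.

\emph{Levi convexity.} Let $n\geq2$. Consider a point with $\tau\leq\epsilon$ and a vector $v$ with $\partial\tilde\rho(v)=0$. Write $v=(v_1,v')$ in the coordinates above, normalized by $|v_1|^2+|v'|^2=1$. Let $\lambda>0$ be a lower bound for $L(\rho)$ on all vectors over $V$ so normalized. Put $D=\partial\tau(v)$ and $m=m(\tau)$. Applying~\eqref{eq:chain} to $\tau^2$ gives
\begin{equation}\label{eq:levi}
L(\tilde\rho)(v)=L(\rho)(v)+\frac m{2\tau}L(\tau^2)(v)-\Big(\frac m\tau-m'\Big)|D|^2.
\end{equation}
In our coordinates, $J$ differs from the standard structure by $O(|y|)$. Hence
\begin{align}
\tfrac12L(\tau^2)(v)&\geq\tfrac14(1+|v'|^2)-C\epsilon,\label{eq:Ltau}\\
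2D&=\frac{\bar z'\cdot v'+(kk'-iy_1)v_1}\tau+O(\tau).\label{eq:D1}
\end{align}
In particular, $|D|\leq\frac12+C\epsilon$. The condition $\partial\tilde\rho(v)=0$ reads
\begin{equation}\label{eq:D2}
2mD=-2\partial\rho(v)=-\rho_0'v_1+O(\tau).
\end{equation}

Where $\tau\geq\epsilon/2$, both $m$ and $m'$ tend to zero with $\mu$ and $\eta$, so~\eqref{eq:levi} is positive. Assume from now on that $\tau\leq\epsilon/2$. Put $\kappa=-\tau m'/m$, so that $0<\kappa\leq1$. By~\eqref{eq:levi} and~\eqref{eq:Ltau},
\begin{equation}\label{eq:S}
L(\tilde\rho)(v)\geq\lambda+\frac m\tau S,\qquad S:=\tfrac14(1+|v'|^2)-(1+\kappa)|D|^2-C\epsilon.
\end{equation}
Let $M=4\sup_V|\partial\rho|$. If $m\geq M$, then $|D|\leq\frac14$ by~\eqref{eq:D2}, and so $S>0$.

Suppose that $m<M$. Then $\tau\geq\tau_0:=(\mu/M)^{1/\beta}$. For $\eta$ small, it follows that
\[
\kappa\leq\beta+\frac\eta{\mu\tau^{1-\beta}}\leq2\beta.
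\]
Put $e=mkk'/\tau$. Since $k\leq\tau$ and $m$ is nonincreasing, $|e|$ is at most both $m(k)|k'|$ and $M|k'|$. So, for $\mu$ and $\eta$ small, \eqref{eq:ends} and~\eqref{eq:middle} give
\begin{equation}\label{eq:e}
|e|\leq\rho_0'/11\quad\text{on }\supp b,\qquad|e|\leq\tau_0\leq\tau\quad\text{off }\supp b.
\end{equation}
Eliminating $D$ from~\eqref{eq:D1} and~\eqref{eq:D2}, and using $m<M$, we obtain
\[
\Big(\frac{\rho_0'+e}m-i\frac{y_1}\tau\Big)v_1=-\frac{\bar z'\cdot v'}\tau+O(\tau/m).
\]
The modulus of the coefficient of $v_1$ is at least that of its real part. Thus
\[
\frac{|\rho_0'+e|}m|v_1|\leq|v'|+O(\tau/m).
\]
Combining this with~\eqref{eq:D2} and~\eqref{eq:e} yields
\[
|D|\leq0.55\,|v'|+C_1\tau/m,
\]
where $C_1$ is independent of $\beta,\epsilon,\mu$ and $\eta$. Let $A=100C_1$.

If $m\geq A\tau$, then $|D|\leq0.55|v'|+0.01$. As $1+\kappa\leq1.2$ and $|v'|\leq1$, we get
\[
(1+\kappa)|D|^2\leq0.37|v'|^2+0.02,
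\]
and so $S\geq0.11-C\epsilon>0$.

If $m<A\tau$, we use $|D|\leq\frac12+C\epsilon$ to get $S\geq-\beta-C\epsilon$. By~\eqref{eq:S},
\[
L(\tilde\rho)(v)\geq\lambda-A(\beta+C\epsilon),
\]
which is positive for $\beta$ and $\epsilon$ small. This covers all cases.
\end{proof}

\subsection{Construction of admissible arcs}
\begin{lm}\label{lm:arc}
Let $\rho$ be a Levi convex exhaustion with only standard critical points, and let $p$ be a critical point of index one. Suppose that one of the two descending half-axes at $p$ enters a component $\Omega$ of $\{\rho<\rho(p)\}$ which contains exactly one local minimum $q$. Then an initial segment of this half-axis extends to a smooth admissible arc from $p$ to $q$ which is radial near $q$, and in whose interior $\rho$ has negative derivative.
\end{lm}
\begin{proof}
Fix a Hermitian metric which is Euclidean in the coordinates~\eqref{eq:std} near each critical point. The points of $\Omega$ which do not flow down to $q$ lie in finitely many flow invariant submanifolds of positive codimension. So the points which do flow down to $q$ are dense in each regular level of $\Omega$, and their trajectories are admissible and radial near $q$.

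Let $p_1$ be a point of the half-axis close to $p$, and let $\Sigma$ be a small neighborhood of $p_1$ in its level set. Use the gradient lines to identify $\Sigma$ with a piece of the level $\rho(p_1)-t$, for $0\leq t\leq\delta$. A descending arc is then a path $u(t)$ in $\Sigma$, and gradient lines are constant paths. It suffices to show that admissible paths which start at $p_1$ and are constant near $t=0$ and $t=\delta$ reach an open subset of $\Sigma$. This is clear for $n=1$.

For $n\geq2$, let $\xi_t$ be the distribution on $\Sigma$ corresponding to $\ker\partial\rho$ on the level $\rho(p_1)-t$. The path $u$ is admissible exactly when $u'(t)\in\xi_t$. Choose frames $W_i(t)$ of $\xi_t$ depending smoothly on $t$. By Levi convexity, $\xi_0$ is a contact structure, so it is bracket generating. By the standard proof of the Chow--Rashevskii and Krener theorems~\cite{AS}, there are indices $i_1,\ldots,i_{2n-1}$ such that
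\[
(s_1,\ldots,s_{2n-1})\mapsto\exp\big(s_{2n-1}W_{i_{2n-1}}(0)\big)\cdots\exp\big(s_1W_{i_1}(0)\big)p_1
\]
is a local diffeomorphism at some arbitrarily small value of $s$.

Let $f_1,\ldots,f_{2n-1}\geq0$ be bump functions of integral one with consecutive disjoint supports in $(0,\delta)$. Solve
\[
u'=\sum_js_jf_j(t)W_{i_j}(t)(u),\qquad u(0)=p_1.
\]
As $\delta\to0$, the map $s\mapsto u(\delta)$ converges in $C^1$ to the preceding map. So, for small $\delta$, its image has nonempty interior.
\end{proof}

\subsection{Removal of the local minima}
\begin{proof}[Proof of Theorem~\ref{tm:onemin}]
Start with a strictly plurisubharmonic Morse exhaustion $\rho^0$ with distinct critical values. By Lemma~\ref{lm:std}, we may assume its critical points are standard. We construct Levi convex exhaustions $\rho^0\geq\rho^1\geq\cdots$. Each has two fewer critical points than its predecessor, and agrees with it near the remaining ones.

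Call a critical point $p$ of $\rho^j$ \emph{merging} if it has index one and its descending half-axes enter different components of $\{\rho^j<\rho^j(p)\}$. By Morse theory, components of sublevel sets are created only at local minima and are joined only at merging points. If $\rho^j$ has no merging point, it has exactly one local minimum since $X$ is connected, and we stop.

Otherwise, let $p_j$ be the lowest merging point. The two components joined at $p_j$ each contain exactly one local minimum. Let $q_j$ be the higher of these two minima. Lemma~\ref{lm:arc} gives an arc from $p_j$ to each of them. The two arcs lie in different components, so their union is embedded. Cut the arc to the lower minimum at a regular point with value in $\big(\rho^0(q_j)-1,\rho^0(q_j)\big)$, and extend the other arc slightly past $q_j$ along a straight line.

Apply Lemma~\ref{lm:cancel} in a tube containing no other critical point, and let $\rho^{j+1}$ be the result. Wherever $\rho^{j+1}\neq\rho^j$, we have
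\begin{equation}\label{eq:locfin}
\rho^j\geq\rho^{j+1}>\rho^0(q_j)-1.
\end{equation}

Suppose the process does not stop. The $q_j$ are distinct critical points of $\rho^0$, so $\rho^0(q_j)\to\infty$. By~\eqref{eq:locfin}, for each $t$ the set $\{\rho^j\leq t\}$ and the restriction of $\rho^j$ to it are independent of $j$ for large $j$. This set contains $\{\rho^0\leq t\}$. Hence the $\rho^j$ converge to a Levi convex exhaustion, whose critical points are those of $\rho^0$ that were never cancelled.

Suppose that two local minima $q\neq q'$ survive. They lie in one component of $\{\rho^0<t\}$ for some $t$, and therefore in one component of $\{\rho^j<t\}$ for every $j$. So every $\rho^j$ has a merging point below $t$, and $\rho^0(p_j)<t$ for all $j$. This is impossible, because the $p_j$ are distinct critical points of $\rho^0$.

In either case we obtain a Levi convex Morse exhaustion with exactly one local minimum. Compose it with a sufficiently convex increasing function to make it strictly plurisubharmonic, and apply Lemma~\ref{lm:std} once more.
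\end{proof}

\end{document}
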